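\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lea}{\lessapprox}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Long Amplifiers and Geodesic Restrictions of Hecke--Maass Forms}
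\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke--Maass form with spectral parameter $t$ on the compact hyperbolic surface attached to a maximal order in a rational quaternion algebra. We prove unconditionally that the $L^2$ norm of $\psi$ on any geodesic segment of unit length is $O(t^{1/40+\epsilon})$, improving the exponent $3/14$ of Marshall. We also show that the Lindel\"of hypothesis for $L$-functions of degree two implies the conjectured bound $O(t^\epsilon)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemannian surface and $\psi$ an $L^2$-normalised Laplace eigenfunction of frequency $t$. One measure of the concentration of $\psi$ is the size of its restriction to a geodesic segment $\ell$ of unit length. Burq, G\'erard and Tzvetkov \cite{BGT} proved that
\be\label{local}
\|\psi|_\ell\|_2\ll t^{1/4},
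\ee
and this is attained on the round sphere. On a hyperbolic surface, where the problem was studied by Reznikov \cite{Re}, the true bound is expected to be $t^\epsilon$.

Suppose now that $X$ is the quotient of the upper half plane by the norm one units of a maximal order in an indefinite quaternion division algebra over $\Q$, and that $\psi$ is a Hecke--Maass form with spectral parameter $t$. Marshall \cite{Ma} used the amplification method of Iwaniec and Sarnak \cite{IS} to lower the exponent in (\ref{local}) to $3/14$. The best published exponent that we know of is $11/76$. It comes from inserting the bound $\|\psi\|_4\ll t^{3/152+\epsilon}$ of Humphries and Khan \cite{HK} into Bourgain's inequality $\|\psi|_\ell\|_2\ll t^{1/8}\|\psi\|_4$ \cite{Bo}. Even an optimal $L^4$ bound, which Ki \cite{Ki} has proved on the modular surface, gives only $1/8$ in this way. On the modular surface more is known for special geodesics. Ghosh, Reznikov and Sarnak \cite{GRS} obtain $t^\epsilon$ on the imaginary axis, and Abou Ali \cite{Al} obtains $t^{7/64+\epsilon}$ on a fixed closed geodesic, where $7/64$ is the exponent towards the Ramanujan conjecture. We prove the following.

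\begin{theorem}\label{main}
For every geodesic segment $\ell\subset X$ of unit length,
\[
\|\psi|_\ell\|_2\ll_\epsilon t^{1/40+\epsilon},
\]
uniformly in $\ell$.
\end{theorem}

It follows that the $t^{-1/2}$-neighbourhood of $\ell$ carries $L^2$ mass $O(t^{-9/20+\epsilon})$. The Kakeya--Nikodym inequality of Blair and Sogge \cite{BS} bounds $\|\psi\|_p$, for $4<p<6$, by $t^{1/4-1/2p}$ times the largest such mass to the power $3/p-1/2$. Letting $p$ tend to $4$ gives the following improvement of the bound in \cite{HK}.

\begin{cor}
We have $\|\psi\|_4\ll_\epsilon t^{1/80+\epsilon}$.
\end{cor}

We have not been able to reach the exponent $\epsilon$ unconditionally. Our method does reach it under a hypothesis that involves only $L$-functions of degree two, and makes no assumption on the sizes of individual Hecke eigenvalues.

\begin{theorem}\label{conditional}
Let $q$ be the discriminant of the quaternion algebra. Assume the Lindel\"of hypothesis on the critical line, uniformly in the archimedean parameters, for the standard $L$-functions of cusp forms on $PGL_2/\Q$ of conductor $q$. Then $\|\psi|_\ell\|_2\ll_\epsilon t^\epsilon$, uniformly in $\ell$.
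\end{theorem}

Unlike \cite{Ma}, we do not treat non-maximal Eichler orders.

We prove Theorem \ref{main} by showing that a microlocal lift of $\psi$ has mass $m\ll t^{1/20+\epsilon}\delta$ in any tube of radius $\delta\ge t^{-1/2}$ about a geodesic segment. Tube masses were estimated using Hecke operators by Bourgain and Lindenstrauss \cite{BL}, and recently by Hou and Huang \cite{HH}. The amplifier of \cite{IS} gives $m\ll\delta^{2/3-\epsilon}$, which is enough when $\delta\ge t^{-3/20}$. It is inefficient because it must allow for the eigenvalues at all small primes to be close to zero.

For thinner tubes we take an amplifier of length $N\ge t$, whose effect on $\psi$ is known from Rankin--Selberg theory. This step, and the second moment count that accompanies it, are related to the theta function method of Khayutin, Nelson and Steiner \cite{KS,KNS}. The geometric side now has too many terms to be estimated one at a time. Cauchy--Schwarz extracts a factor $\delta$ from it, and leaves the mean square of a matrix coefficient over the elements of the order of norm about $N$. The square of the modulus of a matrix coefficient is both nonnegative and positive definite. We may therefore estimate the mean square by reflection, squaring and majorisation, as in the work of Jutila \cite{Ju} and Heath-Brown \cite{HB} on large values of Dirichlet polynomials. This is done in Section \ref{spectral}. In Section \ref{poisson} we sharpen the result by performing the reflection with Poisson summation on the order, which shows that the dual sum is itself confined to a tube.

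\section{Notation}

Let $D$ be an indefinite quaternion division algebra over $\Q$ of discriminant $q$, with a maximal order $R$. Fix an embedding $D\subset M_2(\R)$, so that the reduced norm is $\det$ and the conjugate $\overline x$ is the adjugate matrix. Put
\[
G=\{g\in GL_2(\R):|\det g|=1\},\qquad R(n)=\{\gamma\in R:|\det\gamma|=n\},\qquad\Gamma=R(1),
\]
and $\widetilde x=|\det x|^{-1/2}x$. By Eichler's theorem, one-sided ideals of $R$ are principal and $\Gamma$ contains an element of determinant $-1$ (see \cite{Vo}). Thus $X=\Gamma\backslash G/SO(2)$. We give $\Gamma\backslash G$ volume one, and write $\varrho$ for right translation. We let
\[
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad E_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad E_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
act through $\varrho$, and set $a(s)=\exp(sH)$, $k(\vartheta)=\exp(\vartheta(E_+-E_-)/2)$ and $H^*(U)=U_{11}-U_{22}$. The Casimir operator is $\Omega=-H^2-\frac12(E_+E_-+E_-E_+)$.

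Throughout, $t$ is large and $\eta>0$ is small and fixed. We write $A\lea B$ if $A\ll t^{c\eta}B$ for an absolute constant $c$, and $A\asymp B$ if $A\ll B\ll A$. A quantity is \emph{negligible} if it is $O_A(t^{-A})$ for every $A$. Implied constants never depend on $\psi$ or $\ell$. The Mellin transform of $V$ is written $\breve V$.

\subsection{Hecke operators and $L$-functions}

Let $T_nf(g)=\sum_{\gamma\in\Gamma\backslash R(n)}f(\widetilde\gamma g)$. These operators are self-adjoint, and $T_p^2=1$ for $p\mid q$. For compactly supported functions on $G$, define
\[
Pf(g)=\sum_{\gamma\in\Gamma}f(\gamma g),\qquad I(x;f_1,f_2)=\int_Gf_1(xg)\overline{f_2(g)}\,dg,\qquad I(x;f)=I(x;f,f).
\]
Unfolding gives
\be\label{unfold}
\langle T_nPf_1,Pf_2\rangle=\sum_{\gamma\in R(n)}I(\widetilde\gamma;f_1,f_2).
\ee

We have $L^2(\Gamma\backslash G)=\bigoplus_{j\ge0}\cV_j$, where $\cV_0$ consists of the constants and each $\cV_j$ is an irreducible representation on which $T_n=\sqrt n\lambda_j(n)$ and $\Omega=\Omega_j=1/4+t_j^2$, with $\re t_j\ge0$. Let $\Pi_j$ be the projection to $\cV_j$. The eigenvalues are real, and
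\be\label{hecke}
\lambda_j(n_1)\lambda_j(n_2)=\sum_{d\mid(n_1,n_2),\ (d,q)=1}\lambda_j(n_1n_2/d^2),\qquad|\lambda_j(n)|\le\lambda_0(n)\ll n^{1/2+\epsilon}.
\ee
The spaces with $j\ge1$ correspond to distinct cuspidal representations $\pi_j$ of $PGL_2/\Q$ of conductor $q$ \cite{JL}. By strong multiplicity one, $\psi$ lies in a single space $\cV_{j_0}$. We write $\pi=\pi_{j_0}$ and $\lambda=\lambda_{j_0}$, and let $\varepsilon$ be the character by which $O(2)$ acts on $\psi$. We shall use three standard facts about the representations with $j\geq1$.

\begin{enumerate}[(L1)]
\item The function $L(s,\pi_j)=\sum\lambda_j(n)n^{-s}$ is entire, and $L(s,\pi_j)=\cG_j(s)L(1-s,\pi_j)$ \cite{JL}. The factor $\cG_j$ has modulus one on the critical line. For $\sigma=\re s\le1/2$ it is holomorphic and $\ll_\sigma((1+|\Omega_j|)(1+|s|^2))^{1/2-\sigma}$.

\item We have $\sum_{n\le x}\lambda_j(n)^4\ll x^{1+\epsilon}(1+|\Omega_j|)^\epsilon$. This follows from the symmetric square lift \cite{GJ} and Li's bound for Rankin--Selberg $L$-functions at the edge of the critical strip \cite{Li}.

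\item Suppose that $t_j$ is real, that $\lambda_j(p)=\lambda(p)$ for all $p\mid q$, and that $\varepsilon$ occurs in $\cV_j$. Then
\[
L(s,\pi\times\pi_j)=\xi(s)\sum_n\frac{\lambda(n)\lambda_j(n)}{n^s},\qquad\xi(s)=\zeta(2s)\prod_{p\mid q}(1+p^{-s}),
\]
and $L(s,\pi\times\pi_j)=\cG(s,t_j)L(1-s,\pi\times\pi_j)$ \cite{Ja}, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and
\[
\cG(s,r)=q^{1-2s}\prod_{\pm,\pm}\frac{\Gamma_\R(1-s\pm it\pm ir)}{\Gamma_\R(s\pm it\pm ir)}.
\]
This $L$-function is entire unless $j=j_0$. In that case its only pole is a simple one at $s=1$, with residue $\gg t^{-\epsilon}$ \cite{HL}.
\end{enumerate}

\subsection{Tubes and localised functions}

For $C\ge2$ and $\delta_1\delta_2\le1$, let
\[
B_C(\delta_1,\delta_2)=\{g\in G:|g_{11}|,|g_{22}|\le C,\ |g_{12}|\le C\delta_1,\ |g_{21}|\le C\delta_2\},
\]
and $B_C(\delta)=B_C(\delta,\delta)$. This set is closed under inversion, has volume $\asymp\delta_1\delta_2$, and satisfies $B_CB_C\subset B_{2C^2}$. It is conjugate to $B_C(\sqrt{\delta_1\delta_2})$ by some $a(s)$.

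Put $Z_0=H-it$ and $Z_\pm=t^{-1/2}E_\pm$. These operators are skew-adjoint, and
\be\label{casimir}
\Omega-t^2=-Z_0^2-2itZ_0-\tfrac t2(Z_+Z_-+Z_-Z_+),\qquad[Z_+,Z_-]=2i+2Z_0/t.
\ee
We call a function $f$ on $G$ or $\Gamma\backslash G$ \emph{$\kappa$-localised} if $\|Z_{i_1}\cdots Z_{i_r}f\|_2\ll_r\kappa^r$ for all words of length $r\ge0$. This is a version of the localised vectors of Nelson and Venkatesh \cite{NV}.

A \emph{cutoff at scale $\delta\le1$} is a function $\chi(g)=\chi_0(g_{11},g_{22},g_{12}/\delta,g_{21}/\delta)$, with $\chi_0$ in a bounded subset of $C_0^\infty(\R^4)$. The functions $H\chi$ and $\delta E_\pm\chi$ are again of this form. Hence, if $\delta\ge t^{-1/2}$, the product of $\chi$ with a $1$-localised function is a $1$-localised function on $G$.

For $h\in G$, define the traceless matrix $\Xi_h$ by $\tr(\Xi_hU)=H^*(U)-H^*(h^{-1}Uh)$. Explicitly,
\be\label{Xi}
\Xi_h=2\det h\begin{pmatrix}-h_{12}h_{21}&h_{11}h_{12}\\-h_{21}h_{22}&h_{12}h_{21}\end{pmatrix},\qquad|\det\Xi_h|=4|h_{12}h_{21}|.
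\ee

\begin{lemma}\label{product}
Let $f_1,f_2$ be compactly supported and $\kappa$-localised on $G$, let $h$ lie in a fixed compact set, and put $W(g)=f_1(g)\overline{f_2(gh)}$. Applying $r$ of the operators $U-it\tr(\Xi_hU)$, $U\in\{H,E_\pm\}$, to $W$ gives a sum of $O_r(1)$ terms $c(h)f_1'(g)\overline{f_2'(gh)}$. Here $c(h)\ll_r(\kappa t^{1/2})^r$, and the $f_i'$ are independent of $h$ and have norm $O_r(1)$. Moreover,
\be\label{ortho}
\int_GW\ll_r\left(\frac{\kappa t^{-1/2}}{|h_{12}|+|h_{21}|}\right)^r.
\ee
\end{lemma}

\begin{proof}
We have $UW(g)=(Uf_1)(g)\overline{f_2(gh)}+f_1(g)\overline{((h^{-1}Uh)f_2)(gh)}$. For bounded $U$, the operator $U-itH^*(U)$ is a combination of $Z_0$ and $Z_\pm$ with coefficients $O(t^{1/2})$. This proves the first assertion. Since $\int UW=0$, it gives $(t\tr(\Xi_hU))^r\int W\ll(\kappa t^{1/2})^r$. Finally, $\|\Xi_h\|\gg|h_{12}|+|h_{21}|$, as one sees on multiplying $h_{12}$ and $h_{21}$ by $\det h$.
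\end{proof}

\section{Reduction to tubes}

We use the following form of the microlocal lift of Zelditch \cite{Ze}. For $\phi\in C_0^\infty(1,2)$, let
\[
\Psi_\phi=t^{1/4}\int\phi(s)e^{-its}\varrho(a(s))\psi\,ds.
\]
Fix a nonzero $\phi\ge0$, and write $\Psi=\Psi_\phi$.

\begin{lemma}
The function $\Psi$ is $1$-localised, and $|\langle\Psi,\psi\rangle|\gg t^{-1/4}$.
\end{lemma}

\begin{proof}
The spherical function $\langle\varrho(a(s))\psi,\psi\rangle=P_{-1/2+it}(\cosh s)$ is $O((1+t|s|)^{-1/2})$ for $|s|\le2$. On $[1,2]$ it equals $(\pi t\sinh s/2)^{-1/2}\cos(ts-\pi/4)+O(t^{-3/2})$. The first fact gives $\|\Psi_\phi\|\ll1$ for $\phi$ in any bounded set, and the second gives the lower bound.

We have $Z_0\Psi_\phi=-\Psi_{\phi'}$ and $Z_0Z_+=Z_+(Z_0+1)$. As $E_+\psi=E_-\psi$, we also have $Z_+\Psi_\phi=Z_-\Psi_{e^{-2s}\phi}$. By (\ref{casimir}), $Z_+Z_-$ and $Z_-Z_+$ act on $\cV_{j_0}$ as polynomials in $Z_0$ with bounded coefficients. Every word applied to $\Psi$ therefore has the form $\Psi_{\phi_1}+Z_+\Psi_{\phi_2}$, with $\phi_1,\phi_2$ bounded. It remains to note that $\|Z_+\Psi_\phi\|^2=-\langle Z_+Z_-\Psi_{e^{-2s}\phi},\Psi_\phi\rangle\ll1$.
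\end{proof}

The rest of the paper is devoted to the following estimate.

\begin{prop}\label{tube}
Uniformly for $g\in G$ and $t^{-1/2}\le\delta\le1$, we have
\[
\int_{gB_C(\delta)}|\Psi|^2\ll_{C,\epsilon}t^{1/20+\epsilon}\delta.
\]
Under the hypothesis of Theorem \ref{conditional}, $1/20$ may be replaced by $0$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{conditional}]
The proposition extends to any function $\Psi'$ obtained by applying a fixed word in $Z_0,Z_\pm$ to $\Psi$. This follows by induction from the inequality $\|Zf\|\le\|f\|^{1-1/r}\|Z^rf\|^{1/r}$, with $r$ large and $f(g')=\chi(g^{-1}g')\Psi'(g')$ for a cutoff $\chi$ equal to one near $B_C(\delta)$. Below, $\sum_{\Psi'}$ denotes a sum over boundedly many such functions.

Let $\ell$ be the image of $ga([0,1])$, and let $b\in C_0^\infty(-1,2)$ equal one on $[0,1]$. Put $A(x,\vartheta)=b(x)\Psi(ga(x)k(\vartheta))$. The average of $\Psi$ over $SO(2)$ is $\langle\Psi,\psi\rangle\psi$, so that
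\[
\|\psi|_\ell\|_2^2\ll t^{1/2}\int_\R\Big|\int_0^{2\pi}\widehat A(y,\vartheta)\,d\vartheta\Big|^2dy,
\]
where the Fourier transform is taken in $x$. We apply Cauchy--Schwarz with the weight
\[
w(y,\vartheta)=1+\frac{(y-t\cos\vartheta)^2}{1+t\sin^2\vartheta}.
\]
For $\vartheta,\vartheta_0\in[0,\pi]$ we have $|\cos\vartheta-\cos\vartheta_0|\gg|\vartheta-\vartheta_0|(\sin\vartheta+|\vartheta-\vartheta_0|)$, and so $w(t\cos\vartheta_0,\vartheta)\gg1+t(\vartheta-\vartheta_0)^2$. Hence $\int w(y,\vartheta)^{-1}d\vartheta\ll t^{-1/2}$ for $|y|\le t$, and then also for $|y|>t$. Moreover, $k(\vartheta)^{-1}Hk(\vartheta)=\cos\vartheta\,H+\frac12\sin\vartheta\,(E_++E_-)$, so that
\[
(\partial_x-it\cos\vartheta)A=b'\Psi+b\cos\vartheta\,Z_0\Psi+\tfrac12t^{1/2}b\sin\vartheta\,(Z_++Z_-)\Psi.
\]
Plancherel's theorem now gives
\[
\|\psi|_\ell\|_2^2\ll\sum_{\Psi'}\int_{-1}^2\int_0^{2\pi}|\Psi'(ga(x)k(\vartheta))|^2\,d\vartheta\,dx.
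\]

Near $\vartheta\in\pi\Z$ we use the inequality $\int_0^\tau|f|^2\ll\tau^{-1}\int_0^{2\tau}\vartheta(|f|^2+\tau^2|f'|^2)\,d\vartheta$, which follows by parts. We take $\tau=t^{-1/2}$, so that $\tau\partial_\vartheta=(Z_+-Z_-)/2$. We then use the Sobolev inequality $|\Psi'(g)|^2\ll\int_0^1(|\Psi'|^2+|Z_0\Psi'|^2)(ga(s))\,ds$. The result is
\[
\|\psi|_\ell\|_2^2\ll\sum_{\Psi'}\int_{-1}^2\int_0^{2\pi}\int_0^1|\Psi'(ga(x)k(\vartheta)a(s))|^2\frac{|\sin\vartheta|\,ds\,d\vartheta\,dx}{|\sin\vartheta|+t^{-1/2}}.
\]
The numerator is Haar measure in these coordinates, which are injective for $\sin\vartheta\neq0$. The part where $|\sin\vartheta|+t^{-1/2}\asymp\delta$ lies in $gB_C(\delta)\cup gk(\pi)B_C(\delta)$. Summing Proposition \ref{tube} over dyadic $\delta$ proves both theorems.
\end{proof}

\section{Amplification of the mass in a tube}

\subsection{Hecke returns}

\begin{lemma}\label{count}
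The following bounds hold uniformly in $g,g'\in G$ and $0<\delta\le1$.
\begin{enumerate}[(a)]
\item The number of $\gamma\in R$ with $|(g\gamma g')_{ij}|\le L_{ij}$ for all $i,j$ is $\ll(1+L_{11}L_{22})(1+L_{12}L_{21})$.
\item Let $Y\delta^2\ge1$. Let $M(n)$ be the number of $\gamma\in R(n)$ for which $g^{-1}\gamma g$ has diagonal entries at most $Y^{1/2}$ and off-diagonal entries at most $Y^{1/2}\delta$ in absolute value. Then $\sum_nM(n)^2\ll Y^{3+\epsilon}\delta^4$.
\item For $Y\ge1$, the number of pairs $(l,\gamma)$ with $1\le l\le Y$, $\gamma\in R(l^2)$ and $g^{-1}\widetilde\gamma g\in B_C(\delta)$ is $\ll Y^{1+\epsilon}+Y^3\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After multiplying $g$ on the left and $g'$ on the right by diagonal matrices, we may assume that $L_{11}=L_{22}$ and $L_{12}=L_{21}$. As $\Gamma R\Gamma=R$, we may also assume that $g,g'$ lie in a fixed compact set. Every unit cube then contains $O(1)$ points of $gRg'$.

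(b) We may take $g$ in a compact set, and it suffices to count pairs with equal determinants. Write $2\gamma=\tau+v$ with $\tau\in\Z$ and $v\in R$ traceless, so that $4\det\gamma=\tau^2+\det v$. Let $L=Y^{1/2}\delta$, and let $\pm v_0$ and $v_+,v_-$ be the diagonal and off-diagonal entries of $g^{-1}vg$. There are $O(Y^{1/2}L^2)$ choices of $v$. If $\det v\ne\det v'$, the divisor bound leaves $O(Y^\epsilon)$ choices of $(\tau,\tau')$, and these pairs contribute $O(Y^{1+\epsilon}L^4)$.

If $\det v=\det v'$, then $\tau'=\pm\tau$. It is then enough to show that $-\det v=v_0^2+v_+v_-$ takes each value $O(L^2)$ times. When $|v_0|\ge L$, confining $(v_+,v_-)$ to a unit square confines $v_0$ to $O(1)$ unit intervals. When $|v_0|\le L$, the coordinates of $v$ in a fixed integral basis are $O(L)$. Two of them leave at most two choices for the third, because $\det$ is anisotropic.

(c) The difference of two distinct points $\gamma/l$ and $\gamma'/l'$ has nonzero determinant in $(ll')^{-1}\Z$. The points $g^{-1}\widetilde\gamma g$ are therefore $\gg Y^{-1}$ apart, and the tube contains $O(Y+Y^3\delta^2)$ of them. Apply this with $Y/d$ in place of $Y$, where $d$ is the greatest integer dividing both $l$ and $\gamma$, and sum over $d$.
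\end{proof}

\subsection{The short amplifier}

\begin{prop}\label{short}
If $\Psi'\in\cV_{j_0}$ and $\delta_1\delta_2\le1$, then uniformly in $g$,
\[
\int_{gB_C(\delta_1,\delta_2)}|\Psi'|^2\ll_{C,\epsilon}(\delta_1\delta_2)^{1/3-\epsilon}\|\Psi'\|^2.
\]
\end{prop}

\begin{proof}
By translating $\Psi'$ on the right we may assume that $\delta_1=\delta_2=\delta$. We may also take $\delta$ small and $\|\Psi'\|=1$. Let $f$ be the restriction of $\Psi'$ to the tube, and let $m=\|f\|^2=\langle Pf,\Psi'\rangle$. Put $L=\delta^{-2/3}$. As $\lambda(p)^2-\lambda(p^2)=1$ for $p\nmid q$, there is $e\in\{1,2\}$ such that $|\lambda(p^e)|\ge1/2$ for $\gg L/\log L$ primes $p\in[L,2L]$. Let $\cT=\sum\operatorname{sgn}(\lambda(p^e))p^{-e/2}T_{p^e}$, summed over these primes. Then
\[
(L/\log L)^2m^2\ll\langle\cT^2Pf,Pf\rangle.
\]
Expand the right side using (\ref{hecke}) and (\ref{unfold}). Each term $I(\widetilde\gamma;f)$ is at most $m$, and vanishes unless $g^{-1}\widetilde\gamma g\in B_{2C^2}(\delta)$. If $e=1$, Lemma \ref{count}(a) gives the bound $m(L+L^3\delta^2)$. If $e=2$, Lemma \ref{count}(c) gives $m(L+L^4\delta^2)$. Hence $m\ll L^{-1}\log^2L$.
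\end{proof}

\subsection{Test functions}\label{test}

Fix $0<\theta\le1/20$, and take $\eta$ small in terms of $\theta$. From now on we assume that
\[
\delta_0:=t^{-1/2+3\eta}\le\delta\le t^{-\theta},\qquad\text{and put}\quad Q=t^2\delta^2.
\]
In Proposition \ref{tube} we may take $g$ in a compact set. After conjugating the embedding of $D$ we may assume that $g=1$, and all our estimates are uniform under such conjugations. Let $0\le\chi\le1$ be a cutoff at scale $\delta$ that equals one on $B_C(\delta)$, and let $m=\|\chi\Psi\|^2$. We may assume that
\be\label{mlarge}
m\ge t^\theta\delta.
\ee

We have $\langle P(\chi\Psi),\Psi\rangle\ge m$. By the definition of $\Psi$, there is $s\in[1,2]$ for which $F=\varrho(a(-s))(\chi\Psi)$ satisfies $|\langle PF,\psi\rangle|\gg t^{-1/4}m$. The function $F$ is $1$-localised and supported in a tube of radius $\delta$. Put
\[
F_K=t^{1/4}\int_{O(2)}\varepsilon(k)\varrho(k)F\,dk,\qquad\text{so that}\quad|\langle PF_K,\psi\rangle|\gg m.
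\]
By (\ref{casimir}), $\|(\Omega-t^2)^rF_K\|\ll_rt^{r+1/4}$. The parts of $F_K$ and $PF_K$ with spectral parameter outside $[t-t^\eta,t+t^\eta]$ are therefore negligible.

We have $I(x;F_K)=t^{1/2}\int\varepsilon(k)I(x;\varrho(k)F,F)\,dk$. By (\ref{ortho}), we may restrict this integral with negligible error to the set $K'$ where $|k_{12}|\le t^{-1/2+\eta}$. By polarisation, and up to a negligible error,
\be\label{polar}
|I(x;F_K)|^2\lea\frac1{\vol K'}\int_{K'}\sum_{l=0}^3|I(x;f_{k,l})|^2\,dk,\qquad f_{k,l}=\varrho(k)F+i^lF.
\ee
Conjugation by $k\in K'$ takes each of $Z_0,Z_\pm$ to a combination of $1,Z_0,Z_\pm$ with coefficients $O(t^{2\eta})$. Thus $f_{k,l}$ is $t^{2\eta}$-localised. It is supported in a tube $B_{C'}(\delta)$, and $\|f_{k,l}\|^2\le4m$. In particular, $\|F_K\|^2\lea m$.

Let $\omega$ be the convolution of the indicator function of $[-2t^\eta,2t^\eta]$ with a fixed Schwartz function of integral one whose Fourier transform is supported in $[-1,1]$. Then $\omega$ is entire, and $\omega-1$ is negligible on $[-t^\eta,t^\eta]$. For $|u|\le2\log t$, let $F_u$ be the image of $F_K$ under the point-pair invariant with spherical transform
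\[
\omega(r-t)e^{iur}+\omega(-r-t)e^{-iur}.
\]
By the Paley--Wiener theorem, this kernel is supported within hyperbolic distance $|u|+1$. Its transform has modulus one on $[t-t^\eta,t+t^\eta]$, up to a negligible error. Hence, uniformly in $x$,
\be\label{same}
I(x;F_u)-I(x;F_K)\quad\text{and}\quad I(x;F_0,F_K)-I(x;F_K)\quad\text{are negligible.}
\ee

Write $U^Lf(g)=\frac d{ds}f(e^{sU}g)|_{s=0}$ and $\cL_U=U^L-itH^*(U)$.

\begin{lemma}\label{left}
Applying $r$ of the operators $\cL_H,\cL_{E_\pm}$ to $F_K$ or $F_u$ gives a function of norm $\ll_rt^{1/4}(t\delta)^r$. If $\delta e^{|u|}\lea t^{-\theta}$, then $I(x;F_u,F_K)$ vanishes unless $\|x\|\ll e^{|u|/2}$, and is negligible unless $|x_{12}|+|x_{21}|\ll t^\eta\delta\|x\|$.
\end{lemma}

\begin{proof}
Write $g^{-1}Ug=c_0(g)H+c_+(g)E_++c_-(g)E_-$. Then
\[
(t\delta)^{-1}\cL_U=-i\delta^{-1}\tr(\Xi_gU)+(t\delta)^{-1}c_0Z_0+(t^{1/2}\delta)^{-1}(c_+Z_++c_-Z_-).
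\]
Near the support of $F$, all the coefficients agree with cutoffs at scale $\delta$. So this operator takes $F$ to a $1$-localised function with no larger support, and we may iterate. The functions $F_K$ and $F_u$ are images of $F$ under operators of norm $O(t^{1/4})$ that commute with left translation. This proves the first claim.

The vanishing follows from the support of $F_u$. For $U\in\{H,E_\pm\}$, the derivative $U^L$ acts on $F_u(x\,\cdot)$ as $(xUx^{-1})^L$ acts on $F_u$. Integrating by parts as in Lemma \ref{product}, we find that $I(x;F_u,F_K)$ is negligible unless $\|\Xi_{x^{-1}}\|\ll t^\eta\delta\|x\|^2$. By symmetry the same holds for $\Xi_x$. By (\ref{Xi}), all products of two distinct entries of $x$, except possibly $x_{11}x_{22}$, are then $O(t^\eta\delta\|x\|^2)$. If the largest entry were off the diagonal we would get $1=|\det x|\ll t^\eta\delta\|x\|^2$, which is false. So it is on the diagonal, and the last claim follows.
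\end{proof}

Fix $V\in C_0^\infty(1/2,3)$ with $V\ge0$ and $V=1$ on $[1,2]$, and define
\[
S(Y;f_1,f_2)=m^{-2}\sum_n\frac{V(n/Y)}n\sum_{\gamma\in R(n)}|I(\widetilde\gamma;f_1,f_2)|^2,\qquad S_u(Y)=S(Y;F_u,F_K).
\]
The next two propositions are proved in Sections \ref{spectral} and \ref{poisson} respectively.

\begin{prop}\label{Sbound1}
For $1\le Y\le t^3$ and $|u|\le2\log t$, we have
\[
S_u(Y)\lea Y/t+QY^{-1}t^{-1/2}+(Q/t)^{1/4}.
\]
Under the hypothesis of Theorem \ref{conditional}, we have $S_u(Y)\lea Y/t+1$.
\end{prop}

\begin{prop}\label{Sbound2}
Let $\theta=1/20$, $t^{-3/10}\le\delta\le t^{-3/20}$ and $N=\max(t^{21/20},t^{5/4}\delta)$. Then $S_0(Y)\lea t^{1/10}$ for $t^{-\eta}N\ll Y\ll N$.
\end{prop}

\subsection{The long amplifier}

\begin{prop}\label{long}
Let $t\le N\le Q$ and $N^*=t^2/N$. Then
\[
m/\delta\lea t^\theta+\max_{t^{-\eta}N\ll Y\ll N}S_0(Y)^{1/2}+\max_{\substack{t^{1+\theta}\delta\le Y\lea N^*\\|u|\le2\log t}}t^{-1}Y^{1/4}(N^*)^{3/4}S_u(Y)^{1/2}.
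\]
\end{prop}

\begin{proof}
The operator $\cE=\prod_{p\mid q}\frac12(1+\sqrt p\lambda(p)T_p)$ is an orthogonal projection fixing $\psi$. Put $w_j=m^{-1}\|\Pi_j\cE PF_K\|^2$, so that $\sum w_j\lea1$ and $w_{j_0}\gg m$. Define
\[
\Lambda_u(n)=\sum_{|t_j-t|\le t^\eta}w_je^{iut_j}\lambda_j(n).
\]
Every $j$ that contributes to this sum satisfies the hypotheses of (L3).

Choose $V_1\in C_0^\infty(1/2,1)$ with $\breve V_1(1)=1$ and $\breve V_1(1/2)=0$, and set
\begin{align*}
v(n)&=\frac1{2\pi i}\int_{(2)}\breve V_1(s)\xi(s)(N/n)^s\,ds,\\
h_n(r)&=\frac1{2\pi i}\int_{(-1)}\breve V_1(s)\xi(1-s)\cG(s,r)(nN)^{s-1}\,ds.
\end{align*}
The zero of $\breve V_1$ cancels the pole of $\xi$ in both integrals. Thus $v(n)\ll_A(n/N)^A$, and $v(n)=0$ for $n\ge N$. Write $h_n(r)\omega(r-t)=\int\widehat h_n(u)e^{iur}du$. We integrate $\breve V_1(s)N^{s-1}L(s,\pi\times\pi_j)$ over $\re s=2$, move the contour to $\re s=-1$, apply the functional equation, and sum against $w_j$. With negligible error, this gives
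\be\label{RS}
w_{j_0}\operatorname*{Res}_{s=1}L(s,\pi\times\pi)=\frac1N\sum_nv(n)\lambda(n)\Lambda_0(n)-\sum_n\lambda(n)\int_\R\widehat h_n(u)\Lambda_u(n)\,du.
\ee
The left side is $\gg t^{-\eta}m$.

To estimate $\widehat h_n$, move $s$ to the line $\re s=1-\alpha$, where $\alpha\ge\eta$. There $\cG(s,r)$ is holomorphic for $|\im r|\le\alpha-\eta/2$, and Stirling's formula gives
\[
\cG(s,r)\ll_\alpha t^{2\alpha-1}(1+|s|+|r-t|)^{O(1+\alpha)}.
\]
Here the powers $t^{\pm\im r}$ arising from the two factors that involve $t+r$ cancel. Moving the $r$-integral to the edge of this strip, we obtain
\[
\widehat h_n(u)\ll_\alpha t^{-1+O((1+\alpha)\eta)}(N^*/n)^\alpha e^{-(\alpha-\eta/2)|u|}.
\]
Taking $\alpha=\eta$ gives $\widehat h_n(u)\lea t^{-1}$. Taking $\alpha$ large shows that we may restrict to $ne^{|u|}\lea N^*$. By (L2) and H\"older's inequality, the terms with $n\le t^{1+\theta}\delta$ in the second sum of (\ref{RS}) contribute $\lea t^\theta\delta$.

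Divide the remaining terms of both sums into ranges $Y\le n<2Y$. Let $Z=N$ in the first sum, where $u=0$ and we may assume $Y\gg t^{-\eta}N$, and let $Z=N^*$ in the second. In both cases
\[
Z\delta^2\ge1,\qquad Ye^{|u|}\lea Z,\qquad\delta e^{|u|}\lea t^{-\theta}.
\]
Up to negligible errors, (\ref{unfold}) gives
\[
\Lambda_u(n)=m^{-1}n^{-1/2}\langle\cE T_nPF_u,PF_K\rangle\ll m^{-1}n^{-1/2}\sum_{d\mid q}\sum_{\gamma\in R(dn)}|I(\widetilde\gamma;F_u,F_K)|.
\]
By Lemma \ref{left}, we need only consider $\gamma$ whose diagonal entries are $\lea Z^{1/2}$ and whose other entries are $\lea Z^{1/2}\delta$. Let $M(dn)$ be their number. Lemma \ref{count}(b) and (L2) give $\sum_{n<2Y}\lambda(n)^2M(dn)\lea Y^{1/2}Z^{3/2}\delta^2$. By Cauchy--Schwarz,
\[
\sum_{Y\le n<2Y}|\lambda(n)\Lambda_u(n)|\lea Y^{1/4}Z^{3/4}\delta\max_{d\mid q}S_u(dY)^{1/2},
\]
again up to a negligible error. Inserting this in (\ref{RS}) completes the proof.
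\end{proof}

\begin{proof}[Proof of Proposition \ref{tube}]
Replacing $\delta$ by $\max(\delta,\delta_0)$ costs at most $t^{3\eta}$, so we may assume that $\delta\ge\delta_0$. If $\delta\ge t^{-3/20}$, the first assertion follows from Proposition \ref{short}. Otherwise take $\theta=1/20$, and apply Proposition \ref{long} with
\[
N=t\quad\text{if }\delta\le t^{-3/10},\qquad N=\max(t^{21/20},t^{5/4}\delta)\quad\text{if }\delta>t^{-3/10}.
\]
In the first case $Q\le t^{7/5}$, and Proposition \ref{Sbound1} shows that the first maximum in Proposition \ref{long} is $\lea t^{1/20}$. In the second case this is Proposition \ref{Sbound2}.

We bound the second maximum using Proposition \ref{Sbound1}. The first and third terms there contribute $\lea(t/N)(Q/t)^{1/8}$. This is at most $t^{1/20}$ in the first case, and at most $t^{-1/20+7/80}$ in the second. As $N^*\le t^{3/4}\delta^{-1}$ in both cases, the middle term contributes
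\[
\lea t^{-5/4}(N^*)^{3/4}Q^{1/2}(t^{21/20}\delta)^{-1/4}\le t^{1/20}.
\]
Hence $m\lea t^{1/20}\delta$.

For the conditional assertion, let $\theta>0$ be arbitrarily small. The bound $t^\theta\delta$ is trivial when $\delta\ge t^{-\theta}$. Otherwise, Propositions \ref{long} and \ref{Sbound1} with $N=t$ give $m\lea t^\theta\delta$.
\end{proof}

\section{Spectral estimation of matrix coefficients}\label{spectral}

In this section we prove Proposition \ref{Sbound1}. For weights $\nu(j)\ge0$, put $\widehat\nu(n)=\sum_j\nu(j)\lambda_j(n)$. Given $t\le Q'\le t^2$, we say that $\nu$ is \emph{admissible of conductor $Q'$} if
\begin{enumerate}[(i)]
\item $\widehat\nu(n)\ge0$ for all $n$,
\item $\sum_j\nu(j)\lea1$ and $\nu(0)\lea t^{-1}$,
\item the sum of $\nu(j)$ over $|\Omega_j|>t^\eta Q'$ is negligible.
\end{enumerate}
Write $\cD_j(Y)=\sum_nV(n/Y)\lambda_j(n)n^{-1/2}$.

\begin{lemma}\label{reflect}
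If $\nu$ is admissible of conductor $Q'$ and $1\le Y\le t^3$, then
\[
E(Y):=\sum_j\nu(j)|\cD_j(Y)|\lea Y/t+\min(Y,Q'/Y)t^{-1/2}+(Q'/t)^{1/4}.
\]
Under the hypothesis of Theorem \ref{conditional}, $E(Y)\lea Y/t+1$.
\end{lemma}

\begin{proof}
The term $j=0$ contributes $\lea Y/t$, and by (iii) we may ignore $|\Omega_j|>t^\eta Q'$. The conditional bound then follows by Mellin inversion.

Put $Q_1=t^{2\eta}Q'$. For the remaining $j$, (L1) gives
\[
\cD_j(Y)=\frac1{2\pi i}\int_{(-2)}\breve V(s)Y^s\cG_j(\tfrac12+s)\sum_n\lambda_j(n)n^{s-1/2}\,ds.
\]
We move the contour far to the left for $n>Q_1/Y$, and to $\re s=0$ for the other terms. Up to a negligible error,
\be\label{dual}
|\cD_j(Y)|\le\int_\R|\breve V(iv)|\Big|\sum_{n\le Q_1/Y}\lambda_j(n)n^{iv-1/2}\Big|\,dv.
\ee
Let $\Sigma(Y)=\sum_{n\le Y}\widehat\nu(n)n^{-1/2}$. If $|c_n|\ll1$ and $Z\le t^4$, then (\ref{hecke}), the divisor bound and the positivity (i) give
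\[
\sum_j\nu(j)\Big|\sum_{n\le Z}c_n\lambda_j(n)n^{-1/2}\Big|^2\lea\Sigma(Z^2).
\]
We apply Cauchy--Schwarz and this inequality either to $\cD_j(Y)$ itself or to (\ref{dual}), and obtain
\be\label{recur}
E(Y)\lea1+Y/t+\Sigma\big(9\min(Y,Q_1/Y)^2\big)^{1/2}.
\ee
By (i), $\Sigma$ is increasing, and is bounded by a dyadic sum of values of $E$. So $\Sigma(Y)\lea1+Y/t+\Sigma(9Q_1)^{1/2}$. Taking $Y=9Q_1$ shows that $\Sigma(9Q_1)\lea Q'/t$, and hence $\Sigma(Y)\lea Y/t+(Q'/t)^{1/2}$. Substituting this in (\ref{recur}) proves the lemma.
\end{proof}

For $f\in C_0^\infty(G)$, put $W_h^f(g)=f(g)\overline{f(gh)}$. A change of variable gives
\be\label{square}
|I(x;f_1,f_2)|^2=\int_GI(x;W_h^{f_1},W_h^{f_2})\,dh.
\ee
Define $\nu_f(j)=m^{-2}\int_G\|\Pi_jPW_h^f\|^2dh$. By (\ref{unfold}) and (\ref{square}),
\be\label{nuf}
m^2\sqrt n\,\widehat\nu_f(n)=\sum_{\gamma\in R(n)}|I(\widetilde\gamma;f)|^2,\qquad m^2\nu_f(0)=\int_G\Big|\int_GW_h^f\Big|^2dh=\int_G|I(x;f)|^2dx.
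\ee

\begin{lemma}\label{admissible}
The weights $\nu_f$ satisfy (ii) when $f=f_{k,l}$. They are admissible of conductor $Q$ when $f=F_K$ or $f=F_u$.
\end{lemma}

\begin{proof}
Let $f=f_{k,l}$. The total mass $\widehat\nu_f(1)$ is $O(1)$, as the sum in (\ref{nuf}) has $O(1)$ nonzero terms. The integral $\int W_h^f$ is $O(m)$. By (\ref{ortho}) it is negligible unless $h$ lies in a tube of radius $\delta_0$, which has volume $\lea t^{-1}$. This proves (ii). By (\ref{nuf}), (\ref{polar}) and (\ref{same}), condition (ii) passes to $F_K$ and $F_u$, and (i) is clear from (\ref{nuf}).

To prove (iii), note that $\Omega$ is also a quadratic polynomial in the derivatives $U^L$, and that
\[
U^LW_h^f(g)=(\cL_Uf)(g)\overline{f(gh)}+f(g)\overline{(\cL_Uf)(gh)}.
\]
The operator $P$ has norm $t^{O(1)}$ on functions supported where $f$ is. Lemma \ref{left} therefore gives $\sum_j\nu_f(j)\Omega_j^{2r}\ll_rt^{O(1)}Q^{2r}$, where the exponent of $t$ is independent of $r$.
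\end{proof}

By (\ref{unfold}) and (\ref{square}),
\[
S_u(Y)=m^{-2}\sum_j\cD_j(Y)\int_G\langle\Pi_jPW_h^{F_u},\Pi_jPW_h^{F_K}\rangle\,dh\le\sum_j(\nu_{F_u}(j)+\nu_{F_K}(j))|\cD_j(Y)|.
\]
Proposition \ref{Sbound1} now follows from Lemmas \ref{reflect} and \ref{admissible}.

\section{Poisson summation on the order}\label{poisson}

It remains to prove Proposition \ref{Sbound2}. Under its hypotheses we have
\be\label{ranges}
Q\le t^{17/10},\qquad Qt^{-3/5}\le N\le t^{11/10},\qquad N\geq t.
\ee
By (\ref{polar}) and (\ref{same}), it suffices to show that $S(Y;f,f)\lea t^{1/10}$ for $f=f_{k,l}$. Write $W_h=W_h^f$.

\subsection{A dyadic decomposition}

The function $W_h$ vanishes unless $h$ lies in a tube of radius $\delta$. Divide this tube into $O(\log^2t)$ sets $\cH$, on each of which
\[
\max(|h_{12}|,\delta_0)\asymp\delta_1,\qquad\max(|h_{21}|,\delta_0)\asymp\delta_2,
\]
for some $\delta_1,\delta_2\in[\delta_0,\delta]$. Put $Q'=t^2\delta_1\delta_2\le Q$. By (\ref{square}), we must show that
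\[
S_\cH=m^{-2}\int_\cH\sum_n\frac{V(n/Y)}n\sum_{\gamma\in R(n)}I(\widetilde\gamma;W_h)\,dh
\]
satisfies $S_\cH\lea t^{1/10}$.

Choose $C_1\ll1$ with $\cH\subset B_{C_1}(\delta_1,\delta_2)$. Let $B=B_{2C_1^2}(\delta_1,\delta_2)$ and $\mu(h)=\vol(B\cap hB)/\vol B$. Then $0\le\mu\le1$, we have $\mu\gg1$ on $\cH$, and $\mu$ is supported in $BB$. Define
\[
J(x)=\int_G\mu(h)I(x;W_h)\,dh,\qquad\nu(j)=m^{-2}\int_G\mu(h)\|\Pi_jPW_h\|^2dh,
\]
so that $\sum_{\gamma\in R(n)}J(\widetilde\gamma)=m^2\sqrt n\,\widehat\nu(n)$.

\begin{lemma}
We have $J\ge0$, and $\nu$ is admissible of conductor $Q'$.
\end{lemma}

\begin{proof}
Since $\mu(g^{-1}g')=\vol(gB\cap g'B)/\vol B$ and $B=B^{-1}$, we have
\[
J(x)=\frac1{\vol B}\int_G\Big|\int_{zB}f(xg)\overline{f(g)}\,dg\Big|^2dz\ge0.
\]
This gives (i), and (ii) holds because $\nu\le\nu_f$. For $h\in BB$, Lemma \ref{product} and (\ref{Xi}) show that applying $E_-$, $E_+$ and $H$ to $W_h$ costs factors $O(t\delta_1)$, $O(t\delta_2)$ and $O(t\sqrt{\delta_1\delta_2})$ respectively. Hence $\sum\nu(j)\Omega_j^{2r}\ll_rm^{-2}(Q')^{2r}$, which gives (iii).
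\end{proof}

We have $S_\cH\ll\sum\nu(j)|\cD_j(Y)|$. If $Q'\le t^{7/5}$, Lemma \ref{reflect} and (\ref{ranges}) show that this is $\lea t^{1/10}$. We may therefore assume that $Q'>t^{7/5}$. Then
\be\label{deltas}
t^{-9/20}\le\delta_1,\delta_2\le t^{-3/20},\qquad|h_{12}|\asymp\delta_1,\quad|h_{21}|\asymp\delta_2\quad(h\in\cH).
\ee
We put $Y'=Q'/Y$ and $\upsilon=t^{7/5}/Q'\le1$.

\subsection{The dual sum}

Define $\Theta_h\in C_0^\infty(M_2(\R))$ and its Fourier transform by
\[
\Theta_h(x)=W_h(\widetilde x)\frac{V(|\det x|/Y)}{|\det x|},\qquad\widehat\Theta_h(y)=\int\Theta_h(x)e^{2\pi i\tr(x\overline y)/q}\,dx.
\]
The lattice $R'$ dual to $R$ under this pairing lies in $R$, because the inverse different lies in $q^{-1}R$. Poisson summation gives
\be\label{PS}
S_\cH=m^{-2}\int_\cH\int_G\sum_{\gamma\in R}\Theta_h(\gamma g)\overline{W_h(g)}\,dg\,dh=cm^{-2}\int_\cH\int_G\sum_{y\in R'}\widehat\Theta_h(yg)\overline{W_h(g)}\,dg\,dh,
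\ee
where $c$ depends only on $R$.

\begin{lemma}
With negligible error, we may restrict the last sum to the set $\cY$ of $y\in R'$ with
\[
|\det y|\asymp Y',\qquad|y_{11}|,|y_{22}|\ll t^{7/10}Y^{-1/2},\qquad|y_{12}|\ll t\delta_1Y^{-1/2},\qquad|y_{21}|\ll t\delta_2Y^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $z=yg$ and $e_z(x)=e^{2\pi i\tr(x\overline z)/q}$. Let $U$ run over $H$, $E_\pm$ and the identity matrix, viewed as left-invariant vector fields on $GL_2(\R)$. We have
\[
(U+it\tr(\Xi_hU))e_z=i\sigma_Ue_z,\qquad\sigma_U(x)=\tr\big((2\pi q^{-1}\overline zx+t\Xi_h)U\big).
\]
Let $\sigma^2=\sum\sigma_U^2$, and suppose that $\sigma\ge t^{1/2+3\eta}$ on the support of $\Theta_h$. We integrate by parts, with respect to Haar measure on $GL_2(\R)$, using the operator $-i\sigma^{-2}\sum_U\sigma_U(U+it\tr(\Xi_hU))$, which fixes $e_z$. By Lemma \ref{product}, each transposed factor costs $O(t^{1/2+2\eta})$ in $L^1$ norm when it falls on the amplitude. The derivatives of $\sigma_U$ are $O(t+\sigma)$, so each derivative of a coefficient costs $O(t^{1/2})$. Each step thus gains $t^{1/2+2\eta}/\sigma$. As $\sigma\gg\|y\|$ for large $y$, the total contribution of such $y$ is negligible.

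For the other $y$ there is an $x$ in the support of $\Theta_h$ with
\[
y=\frac q{2\pi\det x}\,xMg^{-1},\qquad M=t\Xi_h+O(t^{1/2+3\eta}).
\]
By (\ref{Xi}) and (\ref{deltas}), we have $|\det M|\asymp Q'$, $M_{12}\ll t\delta_1$, $M_{21}\ll t\delta_2$ and $M_{11},M_{22}\ll t^{7/10}$. Both $\widetilde x$ and $g$ lie in a tube of radius $t^{-3/20}$. Multiplying $M$ by such matrices preserves these bounds, because $t^{-3/20}t\delta_i\le t^{7/10}$ and $t^{-3/20}t^{7/10}\le t\delta_i$.
\end{proof}

For $z\in G$ and $r>0$, put $\Theta_h^*(z,r)=r\widehat\Theta_h(r^{1/2}z)$. In these coordinates, Lebesgue measure is a constant multiple of $r\,dr\,dz$. Applying $r\partial_r$ to $\Theta_h^*$ amounts to replacing $V(x)$ by $-xV'(x)$. Plancherel's theorem on $M_2(\R)$ therefore gives
\[
\int_0^\infty\int_G\big(|\Theta_h^*|^2+|r\partial_r\Theta_h^*|^2\big)\,dz\,\frac{dr}r\ll\|W_h\|^2.
\]
By Mellin inversion we may write $\Theta_h^*(z,r)=\int\Theta_{h,v}(z)r^{iv}dv$, where $\int(1+v^2)\|\Theta_{h,v}\|^2dv\ll\|W_h\|^2$. The contribution of $\cY$ to (\ref{PS}) is then
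\[
cm^{-2}\int_\cH\int_\R\int_G\Theta_{h,v}(z)\sum_{y\in\cY}|\det y|^{iv-1}\overline{W_h(\widetilde y^{-1}z)}\,dz\,dv\,dh.
\]
We apply Cauchy--Schwarz, and in the factor containing the sum over $\cY$ we majorise the indicator function of $\cH$ by a multiple of $\mu$. As $J\ge0$, we obtain, up to a negligible error,
\be\label{CS}
|S_\cH|^2\ll\frac p{m^2(Y')^2}\sum_{y,y'\in\cY}J(\widetilde{y'}^{-1}\widetilde y),\qquad p=m^{-2}\int_\cH\|W_h\|^2dh.
\ee

We have $p\ll m^{-1}\sup_g\int_{g\cH}|f|^2$, and $|f|$ is bounded by the sum of the moduli of two right translates of $\Psi$. Proposition \ref{short} and (\ref{mlarge}) give
\be\label{pbound}
p\lea\min\big(1,\ (\delta_1\delta_2)^{1/3}t^{-1/20}\delta^{-1}\big).
\ee

\subsection{Counting products}

\begin{lemma}\label{pairs}
We have
\[
\frac1{m^2(Y')^2}\sum_{y,y'\in\cY}J(\widetilde{y'}^{-1}\widetilde y)\lea\sum_{n\ll(Y')^2}\frac{\widehat\nu(n)}{\sqrt n}\Big(\frac{\sqrt n}{Y'}+\upsilon\Big).
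\]
\end{lemma}

\begin{proof}
Given $y,y'$, write $yR+y'R=\alpha R$, $y=\alpha\beta$ and $y'=\alpha\beta'$. Put $\gamma=\overline{\beta'}\beta$, $n=|\det\gamma|$ and $e=|\det\beta|$. Then $\widetilde{y'}^{-1}\widetilde y=\pm\widetilde\gamma$. The integer $e$ divides $n$, and $e\asymp\sqrt n\ll Y'$.

There are $x,x'\in R$ with $\beta x+\beta'x'=1$. Conjugating this and multiplying on the right by $\beta$ gives $\beta=\overline x\det\beta+\overline{x'}\gamma$. Hence the left ideal $R\beta=R\gamma+Re$ is determined by $\gamma$ and $e$. By Lemma \ref{count}(a) with $g'=\widetilde\beta$, it contains $O((1+Y'/e)(1+\upsilon Y'/e))$ elements $y$ of $\cY$. Finally, $y'=\pm y\overline\gamma/e$. Each $\gamma\in R(n)$ therefore arises from $\lea Y'n^{-1/2}+\upsilon(Y')^2n^{-1}$ pairs, and the lemma follows since $J\ge0$.
\end{proof}

We now combine (\ref{CS}) with Lemma \ref{pairs}, and apply Lemma \ref{reflect} on each dyadic range $n\asymp Z$. This gives
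\[
|S_\cH|^2\lea1+p\max_{Z\ll(Y')^2}\Big(\frac Zt+\Big(\frac{Q'}t\Big)^{1/4}+\frac{\min(Z,Q'/Z)}{t^{1/2}}\Big)\Big(\frac{\sqrt Z}{Y'}+\upsilon\Big).
\]
The last factor is $O(1)$. By (\ref{ranges}), $Z/t\lea t^{1/5}$ and $(Q'/t)^{1/4}\le t^{7/40}$. Since $Q'>t^{7/5}$, we also have
\[
\min(Z,Q'/Z)t^{-1/2}\upsilon\le t^{9/10}(Q')^{-1/2}\le t^{1/5}.
\]
As $\min(Z,Q'/Z)\sqrt Z\le(Q')^{3/4}$, the one remaining term is $O(pNt^{-1/2}(Q')^{-1/4})$. If $N=t^{21/20}$, this is $O(t^{1/5})$ because $Q'>t^{7/5}$. If $N=t^{5/4}\delta$, then (\ref{pbound}) and $Q'=t^2\delta_1\delta_2$ show that it is $\lea t^{1/5}(\delta_1\delta_2)^{1/12}$. Thus $S_\cH\lea t^{1/10}$ in all cases. This proves Proposition \ref{Sbound2}, and with it Theorem \ref{main}.

\end{document}
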